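# Periodic Reeb flows on the standard contact 5-sphere come from ellipsoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chaidez and Tanny proved that Zoll contact forms on the standard contact 5-sphere are round. We drop the assumption that all orbits have the same minimal period: every Besse contact form on the standard $S^5$, and more generally every K-contact form, is strictly contactomorphic to the boundary of an ellipsoid. For Sasakian contact forms we prove the same in all higher dimensions.

## 1. Introduction

A contact form is *Besse* if all its Reeb orbits are closed, and *Zoll* if they also have the same minimal period. It is *K-contact* if its Reeb flow preserves a Riemannian metric. Besse flows are periodic [Wad], hence K-contact. A form $\alpha$ with Reeb field $R$ is *Sasakian* if some compatible, flow-invariant complex structure on $\xi=\ker\alpha$, extended by $J\partial_r=R$, is integrable on $\mathbb R\times Y$.

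For $w\in(0,\infty)^{n+1}$, the *ellipsoid form* on the unit sphere of $\mathbb C^{n+1}$ is
$$\alpha_w=\frac{\operatorname{Im}\sum \bar z_j\,dz_j}{\sum w_j|z_j|^2}.$$
Its Reeb flow is $z_j\mapsto e^{iw_jt}z_j$. Mazzucchelli and Radeschi [MR] asked whether every Besse form on the standard contact sphere is strictly contactomorphic to an ellipsoid form. The question is recorded as open in [P1].

**Known results.**

- In dimension 3 the answer is yes: see [ABHS] for Zoll forms and [MR, Theorem 1.1] for Besse forms.
- In dimension 5 it is yes for Zoll forms, by Chaidez and Tanny [CT]. For Sasakian forms it follows from McLean's theorem on links of threefold singularities [McL]. Li and Ning [LN] recognize symplectic resolutions of weighted projective planes, assuming the singularity types and an area or ruling condition.
- In higher dimensions, the argument of Li and Zhou [LZ] handles forms that are both Zoll and Sasakian. The topology and quantum cohomology of Zoll quotients are studied in [P2]. Gathercole and Simeonov [GS] pose a conjecture on orbifold compactifications of $\mathbb C^n$, which they interpret as a classification of periodic Sasakian flows on the standard sphere. They prove it when there is a single orbifold point.

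**New results.** We work under the following hypothesis, which the standard sphere satisfies.

> **(H)** $Y$ is an integral homology sphere of dimension $2n+1\ge5$, and $(Y,\xi)$ embeds as a hypersurface of contact type in standard $\mathbb R^{2n+2}$.

**Theorem A.** *Let $(Y,\xi)$ be the standard contact $S^5$, or any 5-manifold satisfying (H). Every K-contact form $\alpha$ for $\xi$ is strictly contactomorphic to an ellipsoid form. In particular, every Besse form comes from a rational ellipsoid.*

*If $g$ is a finite-order diffeomorphism preserving $\alpha$, the strict contactomorphism can be chosen to conjugate $g$ to a diagonal unitary matrix.*

**Theorem B.** *Let $(Y,\xi)$ satisfy (H), in any dimension. Every Sasakian form for $\xi$ is strictly contactomorphic to an ellipsoid form.*

**Corollary C.**

1. *A K-contact manifold with a finite cyclic cover contactomorphic to the standard $S^5$ is strictly contactomorphic to a linear quotient of an ellipsoid boundary.*
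2. *A smooth star-shaped domain in $\mathbb R^6$ with Besse boundary has interior symplectomorphic to an open rational ellipsoid.*
3. *The boundary of a smooth strongly convex domain in $\mathbb R^6$ is strictly contactomorphic to that of a rational ellipsoid if and only if its Ekeland–Hofer spectral invariants satisfy $c_k=c_{k+2}$ for some $k$.*

The theorem of [CT] is the Zoll case of Theorem A, and we do not use it. Some hypothesis on $\xi$ is needed. For odd $k\ge3$, the link of $z_0^k+z_1^2+z_2^2+z_3^2$ is a Besse 5-sphere in which a fixed set is $\mathbb{RP}^3$, so it is not an ellipsoid. We do not settle the non-Sasakian case in dimensions at least 7.

**Method.** We study holomorphic planes asymptotic to a shortest orbit and show that their evaluation map has degree $\pm1$. In the Sasakian case this makes the affine cone smooth, by an argument in the spirit of [CMS]; related uniruling curves appear in [GS]. In dimension 5, the circle symmetry reduces the deformation theory to a line bundle. Automatic transversality [HLS] then replaces integrability, and the planes form a foliation. A deformation in the style of Thurston and Gompf [Go] finishes the proof.

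## 2. Reductions and indices

**Lemma 1 (Moser).** *On a closed manifold, a path of $G$-invariant contact forms $\alpha_t$ with a common Reeb field is induced by a $G$-equivariant isotopy.*

*Proof.* Integrate the field $X_t\in\ker\alpha_t$ defined by $\iota_{X_t}d\alpha_t=-\dot\alpha_t$. ∎

The closure of a K-contact Reeb flow is a torus $\mathbb T$ preserving $\alpha$. Let $G$ be generated by $\mathbb T$ and $g$, with $g=\mathrm{id}$ for Theorem B. This group is compact and abelian, and its component group is cyclic.

Choose a rational $R'\in\operatorname{Lie}\mathbb T$ near $R$. The form $\alpha'=\alpha/\alpha(R')$ is $G$-invariant and Besse, and it is Sasakian if $\alpha$ is. Suppose we identify $\alpha'$ with an ellipsoid form so that $G$ acts diagonally. Then $R$ becomes a diagonal field $(iw_jz_j)$ positively transverse to the standard contact structure, which forces $\alpha=\alpha_w$.

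So from now on **the Reeb flow $\phi^t$ is $2\pi$-periodic** and lies in $G$. Complex conjugation sends $\alpha_w$ to $-\alpha_w$, so we may assume that $\alpha$ induces the coorientation coming from (H).

Since $H^1(Y;\mathbb R)=0$, the embedding in (H) has restricted contact type. After moving it along the Liouville flow and rescaling, $(Y,\alpha)$ bounds a Liouville domain $W\subset\mathbb R^{2n+2}$. By Mayer–Vietoris, $W$ is acyclic. All indices use the ambient trivialization.

For a period $T>0$, let $Y_T=\operatorname{Fix}\phi^T$. Its components $N$ are closed, odd-dimensional and Morse–Bott. Let $\mu(N,T)$ be the lower semicontinuous Conley–Zehnder index, and let $T_0$ be the smallest period.

**Proposition 2.** *Each $Y_T$ is a connected $\mathbb F_2$-homology sphere. Moreover $\mu(Y_{T_0},T_0)=n+2$, and $\mu(Y_T,T)\ge n+4$ for $T>T_0$.*

For convex hypersurfaces, the sets $Y_T$ were shown to be homology spheres in [MR]. The first part of the proof is related to [LZ], and the use of the Smith inequality is borrowed from [CGG].

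*Proof.* Let $\Delta$ be the mean index of the orbits of period $2\pi$. Every orbit of period $T$ has mean index $\hat\mu(T)=\Delta T/2\pi$. The standard index estimates give
$$\hat\mu(T)-n\le\mu(N,T),\qquad \mu(N,T)+\dim N\le\hat\mu(T)+n+1. \tag{1}$$
Also $\mu(N,T+2\pi)=\mu(N,T)+\Delta$. The return maps have finite order, so $\mu(N,T)\equiv n \pmod 2$.

We use three facts about the filtered symplectic homology of $W$ over $\mathbb F_2$.

- For small $T$, the group $SH^{<T}$ is $\mathbb F_2$ in degree $n+1$. The full group $SH$ vanishes [Vi]. Hence $SH_j^{<T}\cong SH_{j+1}^{>T}$.
- A small action window around a period $T$ has homology $\bigoplus_N H_{*-\mu(N,T)}(N;\mathbb F_2)$; see [KvK].
- The Smith inequality $\dim SH^{<T}\le\dim SH^{<2T}$ holds when $2T$ is not a period [Se, SZ].

The class of degree $n+1$ must be killed by a class of degree $n+2$, so (1) gives $\Delta>0$. Thus $\mu$ has a minimum $m$, attained at finitely many periods. Let $T$ be the last of them. By parity, later periods contribute only in degrees at least $m+2$. Hence
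$$SH_{m-1}^{<T-\epsilon}\cong SH_m^{>T-\epsilon}\neq0.$$
Reeb orbits contribute nothing in degree $m-1$, so $m=n+2$.

Now let $2\pi k<T<2\pi k+T_0$ with $k\ge1$. Periods above $T$ contribute in degrees at least $k\Delta+n+2$. So $SH^{<T}$ is supported in degrees at least $k\Delta+n+1$. By (1), the only contribution below action $T$ in those degrees is the fundamental class of $Y_{2\pi k}=Y$. Hence $\dim SH^{<T}\le1$.

The numbers $2^{-j}T$, with $T$ as above, are dense in $(0,\infty)$. The Smith inequality therefore gives $\dim SH^{<T}\le1$ for every non-period $T$.

It follows that the local homology at each period has dimension at most 2. Each component contributes at least 2, so $Y_T$ is a connected homology sphere. One of its two classes kills the generator of $SH^{<T-\epsilon}$, and the other generates $SH^{<T+\epsilon}$.

Suppose the old generator has degree $d\equiv n+1\pmod 2$. Parity forces $\mu(Y_T,T)=d+1$, and the new generator has degree $d+1+\dim Y_T\equiv n+1$. Induction from $d=n+1$ completes the proof. ∎

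## 3. Lines

### The local model

The quotient $S=Y_{T_0}/S^1$ is a closed connected manifold. By Proposition 2, its rational cohomology is generated by the Euler class. A topological generator of $G$ thus has Lefschetz number $\chi(S)>0$. So there is a $G$-invariant orbit $\gamma$ of period $T_0=2\pi/a$, where $a\in\mathbb N$.

The group $G$ acts on $\gamma$ by a character $\chi_0$, whose weight on the Reeb circle is $a$. Its kernel acts on a contact plane along $\gamma$ by a sum of $n$ characters. Extend these to $G$ and multiply by powers of $\chi_0$ so that their Reeb weights satisfy
$$0<b_j\le a.$$
Put $w=(a,b_1,\dots,b_n)$, and write points of $\mathbb C^{n+1}$ as $(x,q)\in\mathbb C\times\mathbb C^n$. The slice theorem and the local form of Lemma 1 identify a neighbourhood of $\gamma$, strictly and equivariantly, with
$$U=\{|q|<\epsilon\}\subset(S^{2n+1},\alpha_w),$$
on which $G$ acts diagonally.

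Choose a $G$-invariant compatible complex structure on $\xi$ that is standard on $U$, shrinking $U$ if needed. Let $J$ be its cylindrical extension to $\hat Y=\mathbb R\times Y$. Translation and the Reeb flow define a $J$-holomorphic $\mathbb C^*$-action, generated by $V=\partial_r$ and $JV=R$.

The map $(r,z)\mapsto(e^{w_jr}z_j)$ identifies $\mathbb R\times U$ biholomorphically with an open set $\mathcal U\subset\mathbb C^{n+1}$, on which $\mathbb C^*$ acts with weights $w$. Using $\mathcal U\subset\mathbb P^1\times\mathbb C^n$, attach a divisor:
$$Z=\hat Y\cup D,\qquad D=\{\infty\}\times\mathbb C^n.$$
Then $Z$ is an almost complex manifold, and the actions extend to it. Let $A=\{q=0\}\subset\mathcal U\cup D$ be the *axis*, the closure of $\mathbb R\times\gamma$.

A **line** is a $J$-holomorphic map $u:\mathbb P^1\to Z$ that meets $D$ only at $\infty$, and does so transversally. Each line has a unique parametrization with
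$$x(u(\zeta))=\zeta+O(1/\zeta).$$
Let $\mathcal M$ be the space of lines so normalized. The groups $\mathbb C^*$ and $G$ act on it by
$$(\lambda*u)(\zeta)=\lambda\cdot u(\lambda^{-a}\zeta),\qquad (g*u)(\zeta)=g\cdot u(\chi_0(g)^{-1}\zeta).$$

Lines are the same as finite-energy planes asymptotic to $\gamma$. Indeed, on such a plane $x$ has a simple pole at infinity. Also $q_j=o(|\zeta|^{b_j/a})$, so $q$ extends holomorphically. The converse is clear. By Stokes, $\int_{\mathbb C}u^*d\alpha=T_0$.

Since $0<b_j\le a$, the orbit $\gamma$ has index $n+2$ in the frame $(\partial_x,\partial_q)$. By Proposition 2, this frame is homotopic along $\gamma$ to the global trivialization. The field $\partial_x$ has a double zero along $D$, so
$$c_1(u^*TZ)=2. \tag{2}$$
Thus the domain and target of $\mathrm{ev}:\mathcal M\times\mathbb P^1\to Z$ have the same expected dimension.

### A perturbation

Choose an $S^1$-invariant function $f\ge0$ on $Y$ with nondegenerate critical circles and the following properties:

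- $f$ vanishes only on $\gamma$;
- $f=|q|^2/\sum w_j|z_j|^2$ on $U$, after shrinking $U$;
- $\gamma$ is the only local minimum of $f$ on $S$.

Such an $f$ exists because $S$ is connected and invariant Morse functions are dense [Was].

Put $\alpha_s=\alpha/(1-sf)$ for small $s\ge0$. On $U$ this is the ellipsoid form with weights $(a,b_1-s,\dots,b_n-s)$. Keeping the complex structure on $\xi$, the construction above gives a smooth family $(Z_s,J_s)$, with lines defined in the same way.

**Lemma 3.** *Let $s_k\ge0$ tend to $0$, and let $u_k$ be lines in $Z_{s_k}$. After affine reparametrization and translation in $r$, a subsequence converges smoothly on $\mathbb P^1$ to a line in $Z$. In particular $\mathcal M/\mathbb R_+$ is compact.*

*Proof.* Use the Euclidean metric on $\mathbb C$ and a cylindrical metric on $\hat Y$. Arrange that $|du_k|\le1=|du_k(0)|$ and $u_k(0)\in\{0\}\times Y$. A subsequence converges locally to a nonconstant finite-energy plane.

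The $d\alpha$-area of such a plane is a period [Ho], hence at least $T_0$. So the limit carries all the area $T_0$, and no area escapes to infinity.

Let $U'=\{|q|\le\epsilon/2\}\subset U$. Let $R_k\ge1$ be the least radius such that $u_k(\{|\zeta|\ge R_k\})$ lies over $U'$. We claim that $R_k$ is bounded.

Otherwise, pass to a subsequence with $R_k\to\infty$. The maps $v_k(\zeta)=u_k(R_k\zeta)$ have area tending to zero on compact subsets of $\mathbb C^*$, so they do not bubble. After translation they subconverge to a zero-area cylinder of action $T_0$. This is the trivial cylinder over an orbit of period $T_0$.

That orbit meets the invariant set $\partial U'$, so it lies in $\partial U'$. In coordinates the limit is therefore $\zeta\mapsto(\zeta x',\zeta q')$ with $q'\ne0$. But $q\circ v_k$ is holomorphic on $\{|\zeta|\ge1\}\cup\{\infty\}$, so
$$\max_{|\zeta|=2}|q\circ v_k|\le\max_{|\zeta|=1}|q\circ v_k|.$$
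This contradiction proves the claim.

So on a fixed disc around $\infty$, the functions $1/x\circ u_k$ and $q\circ u_k$ are holomorphic. They converge on its boundary, hence on the disc. By the argument principle, the limit meets $D$ once, transversally. ∎

## 4. The evaluation map has degree ±1

Call $P\in\hat Y\setminus A$ *regular* if, at each point of $\mathrm{ev}^{-1}(P)$, the linearized Cauchy–Riemann operator is onto and $d\,\mathrm{ev}$ is invertible.

The fibre $\mathrm{ev}^{-1}(P)$ is compact by Lemma 3. Indeed, the marked points cannot tend to $\infty$, because $P$ does not lie over $\gamma$, and so the translations stay bounded. For regular $P$, let $\deg(P)$ be the signed count of the fibre, using the canonical orientation for holomorphic spheres [MS].

**Proposition 4.** *If $P$ is regular, then $\deg(P)=\pm1$.*

*Proof.* We use the standard compactness, transversality, gluing and orientation theorems for punctured curves [BEHWZ, We, Pa, BM]. Only regular curves are glued, and only along one simple nondegenerate orbit.

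**Step 1: an ambient count.** Choose rationally independent positive weights $v_0,\dots,v_n$, with $v_0$ the largest. Identify $\mathbb C^{n+1}\setminus0$ holomorphically with the symplectization of $\alpha_v$. Its symplectic form is $dd^ce^r$, where $d^ch=-dh\circ i$. Modify $e^r$ inside the unit ball to a smooth strictly plurisubharmonic function on $\mathbb C^{n+1}$.

Let $\gamma_v$ be the shortest orbit of $\alpha_v$. By Liouville's theorem, the holomorphic planes asymptotic to $\gamma_v$ are the planes $q=\text{const}$. They are regular, and exactly one passes through each point.

Planes asymptotic to a shortest orbit are somewhere injective, and their point-constrained moduli space cannot break. So their signed count through a point remains $\pm1$ under compactly supported changes of the compatible almost complex structure.

The symplectization of $\alpha_v$ is symplectomorphic to standard $\mathbb R^{2n+2}\setminus0$. After translation and dilation, $W$ therefore embeds in a region $\{0<r<r_1\}$. Change the primitive by an exact form supported near $Y$, so that it restricts to $c\alpha$ for a constant $c>0$. Nearby hypersurfaces carry the forms $c\alpha_s$. Put $\Lambda=2\pi e^{r_1}/(cv_0)$.

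**Step 2: choice of $s$.** For small $s>0$, the orbits of $\alpha_s$ of period at most $\Lambda$ are nondegenerate covers of critical circles of $f$. Such an orbit in $Y_T$ has period $T/(1-sf)$ and index $\mu(Y_T,T)+\operatorname{ind}(f|_{Y_T})$ [Bo, §2].

Hence $\gamma$ is the unique shortest orbit. By Proposition 2, all these orbits satisfy
$$\mathrm{CZ}\ge n+2,\quad\text{with equality only for }\gamma. \tag{3}$$
By Lemma 3 and the implicit function theorem, $P$ remains regular for $J_s$, with the same count.

This count agrees, up to one overall sign, with the count of punctured planes. Near the puncture, both linearized operators are the standard $\bar\partial$ in the coordinates $(x,q)$. In both settings the admissible holomorphic sections are those with $\delta x=O(\zeta)$ and $\delta q=O(1)$. The two point-constrained problems have index zero modulo reparametrization. They have the same kernel, and this remains true after any zeroth-order perturbation with compact support in $\mathbb C$. So they have the same regular solutions and the same mod 2 spectral flow, which determines relative signs.

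**Step 3: neck stretching.** Stretch the neck along $(Y,c\alpha_s)$, using $J_s$ in the neck and a generic structure in the cobordism above it. Place the point constraint at $P$ in the middle of the neck. Consider a limit building of the planes from Step 1. All orbits of $\alpha_s$ in it have period at most $\Lambda$.

A nontrivial top component in the symplectization of $\alpha_v$ would be a plane, since $\gamma_v$ is shortest. It would then be the whole building and would miss the constraint. So the top curve lies in the cobordism. It has the simple positive end $\gamma_v$ and negative ends $\gamma_1,\dots,\gamma_k$, with $k\ge1$. It is somewhere injective, so
$$0\le\operatorname{ind}=2n-\sum_{i=1}^k\bigl(\mathrm{CZ}(\gamma_i)+n-2\bigr).$$
By (3), $k=1$ and $\gamma_1=\gamma$.

Since $\gamma$ is shortest, the first nontrivial curve below has no negative ends. The trivial cylinder over $\gamma$ misses $P$. So this curve is a $J_s$-plane in $\hat Y$ through $P$.

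The same index and action argument shows that there are finitely many rigid cylinders from $\gamma_v$ to $\gamma$. Let $\kappa\in\mathbb Z$ be their signed count. For a long neck, each pair of a cylinder and a plane glues to exactly one regular plane, and signs multiply. Hence $\kappa\cdot\deg(P)=\pm1$, and both factors are integers. ∎

## 5. Proof of Theorem B

Now let $J$ be integrable. Then $C=\hat Y\cup\{o\}$ is a normal affine variety, whose coordinate ring is positively graded by the $\mathbb C^*$-action; see [BG] and [LZ, §2.1]. We show that $C$ is smooth. For this we apply §3 with $G$ equal to the Reeb circle.

**Arranging the local model.** Choose a $\mathbb Z_a$-equivariant holomorphic slice $\sigma(q)$ through a point of $\gamma$. Then
$$r\circ\sigma=\operatorname{Re}h+Q+O(|q|^3),$$
with $h$ an invariant holomorphic polynomial and $Q$ a positive Hermitian form. Replace $\sigma$ by $e^{-h}\cdot\sigma$, and change $q$ linearly and equivariantly so that $Q=|q|^2/2a$.

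Identify $\lambda\cdot\sigma(q)$ with $\lambda\cdot(1,q)\in\mathbb C^{n+1}$. Then $r$ differs from the model coordinate $r_w$ by a $\mathbb C^*$-invariant function that is $O(|q|^3)$ on the slice. Cutting off this difference near $q=0$ is a $C^2$-small change of $r$.

By Lemma 1, the new Sasakian form $d^cr$ on $\hat Y/\mathbb R$ is strictly contactomorphic to the old one. It has the same cone and agrees with the model near $\gamma$. So Proposition 4 applies to the integrable $J$.

**A variety of lines.** Embed $C$ by homogeneous generators $X_i$ of weights $d_i>0$. Let $p=(1,0)\in\gamma$. Then $X_i(p)=0$ unless $a\mid d_i$, and the axis is parametrized by
$$u_0(\zeta)=\bigl(X_i(p)\,\zeta^{d_i/a}\bigr)_i.$$
Fix $i_0$ with $X_{i_0}(p)\ne0$. Let $B$ be the reduced affine scheme of polynomial maps $u:\mathbb C\to C$ such that

- $\deg(X_i\circ u-X_i\circ u_0)<d_i/a$ for every $i$;
- the coefficient of $\zeta^{d_{i_0}/a-1}$ in $X_{i_0}\circ u$ is zero.

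For an entire map $u$, the first condition is equivalent to $\lambda^{-1}\cdot u(\lambda^a)\to p$ as $\lambda\to\infty$. The second fixes translations of $\zeta$. So unparametrized lines correspond bijectively to the elements of $B$ that avoid $o$. The action $*$ gives the coefficient of $\zeta^k$ in $X_i\circ u-X_i\circ u_0$ the weight $d_i-ka>0$. Thus $B$ is a weighted cone with vertex $u_0$.

Suppose $u\in B$ and $u(\zeta_0)=o$. Put
$$\nu=\min_i\frac{\operatorname{ord}_{\zeta_0}(X_i\circ u)}{d_i}>0.$$
As $t\to0^+$, the point $t^{-\nu}\cdot u(\zeta_0+t)$ converges to a point of $\hat Y$ fixed by $\phi^{2\pi\nu}$. Minimality of $T_0$ gives $\nu\ge1/a$. The degree bounds then force $u(\zeta)=u_0(\zeta-\zeta_0)$, and the second condition gives $\zeta_0=0$.

Hence the equivariant evaluation map $E:B\times\mathbb C\to C$ has $E^{-1}(o)=\{(u_0,0)\}$. All weights are positive, so $E$ is finite by the graded Nakayama lemma.

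**Smoothness.** Over a general point $P$, the source is smooth and $E$ is a local isomorphism. For $(u,\zeta)\in E^{-1}(P)$, global sections therefore span $u^*TZ$ at $\zeta$. So this bundle is a sum of line bundles of nonnegative degree, and its $H^1$ vanishes. Thus $P$ is regular. All signs are positive, because the operators are complex linear.

By Proposition 4, $E^{-1}(P)$ is a single point. So $B$ has exactly one component $B'$ of dimension $n$, and $B'\times\mathbb C\to C$ is finite and birational. Since $C$ is normal, this map is an isomorphism.

The component $B'$ is closed and invariant, so it contains $u_0$. The point $E(u_0,1)=p$ is smooth, so $B'$ is smooth at $u_0$. Therefore $C$ is smooth at $o=E(u_0,0)$.

Lift a $\mathbb T$-eigenbasis of the cotangent space at $o$ to eigenfunctions on $C$. They generate the coordinate ring and identify $C$ with $\mathbb C^{n+1}$, with $\mathbb T$ acting diagonally. On $\hat Y/\mathbb R$, the form $\alpha$ and the corresponding ellipsoid form have the same Reeb field. Their differentials are positive for the same complex structure on $TY/\mathbb RR$. So the segment between them consists of contact forms, and Lemma 1 proves Theorem B. ∎

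## 6. Dimension five: the lines form a foliation

Now $n=2$, and $J$ is as in §3, with no integrability or genericity assumption. Let $\mathcal M^0\subset\mathcal M$ be the open invariant set of lines for which $du$ and $V$ are complex linearly independent at every point of $\mathbb P^1$. Define $\tau(u)\in\mathbb C^2$ by $u(\infty)=(\infty,\tau(u))$. The field $V$ vanishes at $(\infty,0)$, so $\tau\ne0$ on $\mathcal M^0$.

**Lemma 5.** *The space $\mathcal M^0$ is a nonempty 4-manifold, and $\mathrm{ev}:\mathcal M^0\times\mathbb P^1\to Z$ is an open embedding.*

*Proof.* For $u\in\mathcal M$, write the linearized operator as $L_u=L'+L''$. Here $L'$ is complex linear, and $L''$ is antilinear of order zero. The operator $L'$ makes $u^*TZ$ a holomorphic bundle.

Since the flows of $V$ and $JV$ preserve $J$, the complex linear map
$$(du,V):T\mathbb P^1\oplus\mathcal O\to u^*TZ$$
intertwines $\bar\partial$ with $L_u$. So it is holomorphic, and $L''$ vanishes on its image. It is generically injective, because $u$ has positive $d\alpha$-area.

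Let $z(u)$ be the number of zeros of $du\wedge V$, counted with multiplicity. The saturation $F$ of the image is a holomorphic subbundle of degree $2+z(u)$, and $L''|_F=0$. By (2), the quotient line bundle $\mathcal N=u^*TZ/F$ has degree $-z(u)$. It inherits a real Cauchy–Riemann operator $L_{\mathcal N}$. By the similarity principle, a nonzero element of $\ker L_{\mathcal N}$ has only isolated positive zeros.

*Suppose $z(u)=0$.* Then $L_{\mathcal N}$ has index 2, and nonzero elements of its kernel never vanish. So it is onto, and its kernel evaluates isomorphically onto every fibre. The same holds for $\bar\partial$ on $\mathcal O$. Hence it holds on the normal bundle of $u$, which is an extension of $\mathcal N$ by $\mathcal O$.

Thus $u$ is regular, and $\mathrm{ev}$ is a local diffeomorphism along $\{u\}\times\mathbb P^1$. The argument applies to $L'+tL''$ for all $t\in[0,1]$, so the sign is $+1$.

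*Suppose $z(u)>0$.* Then $\ker L_{\mathcal N}=0$, so $\ker L_u$ consists of sections of $F$. We claim that such lines sweep out a set of measure zero.

Let $m=\dim\ker L_u$. By finite-dimensional reduction, all $J$-spheres $u'$ near $u$ lie in an $m$-dimensional manifold $K$ of smooth maps, with $\ker L_{u'}\subset T_{u'}K$. If $u'$ also has $z(u')>0$ and kernel dimension $m$, the inclusion is an equality. Then $\{u'\}\times\mathbb P^1$ consists of critical points of the evaluation $K\times\mathbb P^1\to Z$. For each $m$, countably many such $K$ suffice, so Sard's theorem proves the claim.

Almost every $P$ is therefore regular, with all its preimages in $\mathcal M^0\times\mathbb P^1$ and of sign $+1$. By Proposition 4 it has exactly one preimage. A local diffeomorphism with this property is injective, since two points with the same image would produce an open set of values with two preimages. ∎

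The next lemma uses three local facts about nonconstant holomorphic germs in an almost complex 4-manifold [McD; MW; MS, Appendix E].

- **(L1)** A germ factors as an injective germ composed with a holomorphic function.
- **(L2)** Two germs through a point either have an isolated intersection there, or factor through a common injective germ.
- **(L3)** An injective holomorphic disc that is a smooth limit of embedded holomorphic discs has no interior critical point. This is the local adjunction formula.

**Lemma 6.** *The set $\mathcal M^0$ is closed in $\mathcal M$, and its lines avoid $A$.*

*Proof.* Let $u_k\in\mathcal M^0$ converge to $u\in\mathcal M$.

**Step 1: avoiding the axis.** Use the coordinate $t=1/x$. Near $D$, a line $v\in\mathcal M^0$ is a holomorphic graph $q=g_v(t)$ with $g_v(0)\ne0$. Near any point $(t_0,0)$, consider the holomorphic map
$$h_v(t,\lambda)=\bigl(t,\ \lambda\cdot g_v(\lambda^at)\bigr).$$
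For $\lambda\ne0$ this point lies on the line $\lambda*v$. For $\lambda=0$ it lies on $A$.

Suppose $v$ passes through $(t_0,0)$. Since $h_v(t_0,\lambda)\to(t_0,0)$, Lemma 5 gives $\lambda*v\to v$ as $\lambda\to0$. This is impossible, because $\tau(\lambda*v)\to0$. So lines in $\mathcal M^0$ avoid $A$.

The germ $h_v$ is finite. Its image is therefore a complex hypersurface germ $H_v$ at $(t_0,0)$, contained in $A\cup\mathbb C^*\cdot v(\mathbb P^1)$. By Lemma 5, the germs belonging to different $\mathbb C^*$-orbits in $\mathcal M^0$ meet only in $A$.

Suppose $u(\zeta_0)=(t_0,0)$, where $\zeta_0=\infty$ is allowed. The germ of $u$ does not lie in $A$, so it lies in $H_v$ for at most one orbit. There are uncountably many orbits. Choose $v$ outside this orbit and outside the orbits of all the $u_k$.

Apply Hurwitz's theorem to a defining function of $H_v$ composed with $u_k$. It shows that $u_k$ meets $H_v$ for large $k$. Then $u_k$ meets $A$ or a line in the orbit of $v$, a contradiction. So $u$ avoids $A$.

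**Step 2: local projections of $u$ are injective.** The $\mathbb C^*$-action on $Z\setminus A$ is locally free. Its local quotients are almost complex 4-manifolds, with holomorphic projections $\pi$. The zeros of $du\wedge V$ are the critical points of $\pi\circ u$.

A holomorphic disc in a local quotient has local holomorphic lifts, obtained by solving a scalar $\bar\partial$-equation. Two lifts differ by the action of a holomorphic $\mathbb C^*$-valued function.

Consider the set
$$\Gamma=\{(\zeta,\zeta',\lambda)\in\mathbb P^1\times\mathbb P^1\times\mathbb C^*:\ u(\zeta')=\lambda\cdot u(\zeta)\}.$$

This set is compact. To see this, define $\rho$ on $\mathbb C^2$ by $\rho=1$ on the unit sphere and $\rho(\lambda\cdot q)=|\lambda|\rho(q)$. For small $\delta>0$, put $\varrho=\min(\rho(q),\delta e^r)$ on $\mathcal U\cup D$, and $\varrho=\delta e^r$ elsewhere. Then $\varrho$ is continuous and positive on $Z\setminus A$, and $\varrho(\lambda\cdot y)=|\lambda|\varrho(y)$. So $|\lambda|$ is bounded above and away from zero on $\Gamma$.

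The set $\Gamma$ is also complex analytic. Near a non-isolated point $(\zeta_0,\zeta_0',\lambda_0)$, fact (L2) and the lifting property give
$$\lambda_0\cdot u(\zeta)=h_1(\zeta)\cdot c(\varphi_1(\zeta)),\qquad u(\zeta')=h_2(\zeta')\cdot c(\varphi_2(\zeta')).$$
Here $c$ lifts an injective disc, and $h_i,\varphi_i$ are holomorphic. So $\Gamma$ is locally defined by
$$\varphi_1(\zeta)=\varphi_2(\zeta'),\qquad \lambda h_1(\zeta)=\lambda_0h_2(\zeta').$$

The holomorphic function $\lambda$ therefore takes finitely many values on $\Gamma$. In particular $\lambda=1$ near each point $(\zeta_0,\zeta_0,1)$. Hence, if $\pi\circ u$ were a multiple cover near $\zeta_0$, then $u$ would be one too. But $u$ is simple, because it meets $D$ once transversally, so its injective points are dense. By (L1), $\pi\circ u$ is injective near $\zeta_0$.

**Step 3: local projections of $u$ are immersed.** The maps $\pi\circ u_k$ are immersions. We show that they are injective on a fixed small disc around $\zeta_0$.

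A double point gives $u_k(\zeta')=\lambda\cdot u_k(\zeta)$ with $\lambda$ close to 1. Lemma 5 then gives $\lambda*u_k=u_k$. So $\lambda$ fixes $\tau(u_k)\ne0$, and hence $\lambda^{b_1b_2}=1$. If the disc is small enough, this forces $\lambda=1$, and then $\zeta=\zeta'$.

By (L3), $\pi\circ u$ is immersed at $\zeta_0$. Since $\zeta_0$ was arbitrary, $u\in\mathcal M^0$. ∎

By Lemmas 3 and 6, $\mathcal M^0/\mathbb R_+$ is compact. The equivariant open embeddings
$$\tau:\mathcal M^0\to\mathbb C^2\setminus0,\qquad \mathrm{ev}:\mathcal M^0\times\mathbb P^1\to Z\setminus A$$
therefore have closed images, as one sees using $\rho$ and $\varrho$. Their targets are connected, so both are diffeomorphisms.

## 7. Proof of Theorem A

Put $u_q=\tau^{-1}(q)$. The map
$$\Phi:\mathbb C\times(\mathbb C^2\setminus0)\to\hat Y\setminus A,\qquad\Phi(x,q)=u_q(x),$$
is a diffeomorphism, equivariant for $\mathbb C^*$ and $G$. Extend it by the identity on $\mathbb C^*\times\{0\}$.

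**Lemma 7.** *The extension $\Phi:\mathbb C^3\setminus0\to\hat Y$ is a $C^1$-diffeomorphism, and $d\Phi=\mathrm{id}$ along the axis.*

*Proof.* Write $\Phi=\mathrm{id}+(e_0,e_1,e_2)$ near the axis. For $q$ near the unit sphere and $|x|$ large, each $e_i$ is smooth in $(1/x,q)$ and holomorphic in $1/x$. It vanishes at $1/x=0$, by the normalization of lines. Equivariance gives, with $\rho=\rho(q)$,
$$e_i(x,q)=\rho^{w_i}e_i(\rho^{-a}x,\ \rho^{-1}\cdot q).$$
So for $x$ in a compact subset of $\mathbb C^*$ and $q\to0$,
$$e_i,\ \partial_xe_i=O(\rho^{w_i+a}),\qquad \partial_{q_j}e_i,\ \partial_{\bar q_j}e_i=O(\rho^{w_i+a-b_j}).$$
All of these tend to zero, because $b_j\le a$. ∎

Dividing by $\mathbb R_+$ gives a $G$-equivariant $C^1$-diffeomorphism $\varphi:S^5\to Y$. Consider the continuous 2-forms
$$\omega_0=d\alpha_w,\qquad \omega_1=\varphi^*d\alpha$$
on the complex rank-two bundle $Q=TS^5/\mathbb RR=T\mathbb C^3/\mathbb CV$.

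Both are nondegenerate, and they agree along $\gamma$. So both induce the complex orientation, and both tame $i$ on a neighbourhood $U_1$ of $\gamma$. Off $\gamma$, let $\ell\subset Q$ be the complex line spanned by $\partial_x$. Both forms are positive on $\ell$. For $\omega_1$ this holds because $u_q$ is holomorphic and $du_q\wedge V\ne0$.

We now construct a semipositive form with kernel $\ell$ outside $U_1$. The function $\log\rho$ is the symplectization coordinate for $\alpha_{(b_1,b_2)}$ on $\mathbb C^2\setminus0$. It is therefore plurisubharmonic, with Levi form of rank one. Let $\psi$ be a regularized maximum of
$$\log\rho(q)\qquad\text{and}\qquad \tfrac1a\log|x|-c.$$
Take $c$ so large that $\psi=\log\rho(q)$ near $S^5\setminus U_1$.

The function $\psi$ is smooth and plurisubharmonic on $\mathbb C^3\setminus0$. It is invariant under the diagonal torus, and $\psi(\lambda\cdot z)=\psi(z)+\log|\lambda|$. Hence $\beta=d^c\psi|_{S^5}$ is invariant and $\beta(R)=1$. The form $\eta=d\beta$ is a semipositive $(1,1)$-form on $Q$, with kernel exactly $\ell$ outside $U_1$.

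Put $\omega_t=(1-t)\omega_0+t\omega_1$. For $t\in[0,1]$ and $k\ge0$, the form $\omega_t+k\eta$ tames $i$ on $U_1$. Outside $U_1$,
$$(\omega_t+k\eta)^2=\omega_t^2+2k\,\omega_t\wedge\eta,\qquad \omega_t\wedge\eta>0.$$
So for large $K$, the form $\omega_t+k\eta$ is nondegenerate along the whole polygonal path
$$(t,k):\quad(0,0)\to(0,K)\to(1,K)\to(1,0).$$

This condition is $C^1$-open in $\varphi$, so we may replace $\varphi$ by a nearby smooth equivariant diffeomorphism. Along the same path, the forms
$$\frac{(1-t)\alpha_w+t\,\varphi^*\alpha+k\beta}{1+k}$$
are then $G$-invariant contact forms with Reeb field $R$. They join $\alpha_w$ to $\varphi^*\alpha$. Lemma 1 gives a $G$-equivariant strict contactomorphism from $(S^5,\alpha_w)$ to $(Y,\alpha)$. With the reduction in §2, this proves Theorem A. ∎

## 8. Proof of Corollary C

For (1), apply Theorem A to the lifted form, with $g$ a generator of the deck group.

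For (2), let $W$ be the domain. The strict contactomorphism extends homogeneously to a symplectomorphism $\operatorname{int}W\setminus0\to\operatorname{int}E\setminus0$, where $E$ is a rational ellipsoid. It maps radial rays to radial rays. So the two interiors become symplectomorphic after removing from each a properly embedded copy of $[0,\infty)$ starting at the origin. Removing such a ray does not change the symplectomorphism type of a symplectic manifold [St, KT].

For (3), the spectral condition is equivalent to the Besse property [GGM], so Theorem A applies. ∎
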